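# Quasi-isometric classification and rigidity of large-type Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all large-type Artin groups up to quasi-isometry, by a finite combinatorial test on their defining graphs. We prove the conjectures of Huang, Osajda and Vaskou on automorphisms of the intersection graph and on quasi-isometric rigidity. We also describe all Artin generating sets of the one-ended groups of rank at least three, which proves Jones's chunk rigidity conjecture. The main tool is a homological way to recognise fundamental domains in the intersection graph.

## 1. Introduction

Let $\Gamma$ be a finite simplicial graph with edge labels $m_{ab}\ge3$, and let $A=A_\Gamma$ be the associated large-type Artin group. **Unless stated otherwise, defining graphs are connected and have at least three vertices.**

Such a graph is *twistless* if it stays connected after deleting any vertex, or the two ends of any edge. It is *star rigid* if no nontrivial label-preserving automorphism fixes the star of a vertex pointwise. A *block* is a maximal connected subgraph with no cut vertex of its own. A block is either a single edge, called a *bridge*, or it is *thick*. An *even leaf* is an even-labelled edge with an end of valence one.

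The *intersection graph* $I_\Gamma$ has as vertices the maximal infinite cyclic subgroups among those whose centraliser is not virtually abelian. Two vertices are adjacent if they commute. We write $C_\Gamma$ for the Cayley complex.

### Previous results

Behrstock and Neumann [BN] classified the groups $A_\Gamma$ up to quasi-isometry when $\Gamma$ is a tree. For triangle-free twistless graphs, Crisp [Cr] computed $\operatorname{Aut}(I_\Gamma)$. From this Huang–Osajda [HO] obtained quasi-isometric rigidity, and Horbez–Huang [HH] obtained measure equivalence rigidity. Huang, Osajda and Vaskou [HOV] extended these results to graphs with a twistless hierarchy terminating in twistless stars and, using [BMV], to twistless graphs with all labels at least $6$. They conjectured that rigidity holds for every twistless graph. To our knowledge, quasi-isometry classes were known only for these twistless families and for trees.

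Automorphisms were described for triangle-free graphs [Cr], complete graphs [V2], the graphs of [HOV], and graphs with labels at least $6$ and no cut vertex [BMV]. Jones [J1, J2] determined much of the structure of $\operatorname{Out}(A_\Gamma)$ under a hypothesis called chunk rigidity, which he conjectured always holds.

### New results

Put $\Delta_{ab}=aba\cdots$, with $m_{ab}$ letters. Suppose $\Gamma$ is the union of proper full subgraphs $\Gamma_1,\Gamma_2$ meeting in an edge $ab$ or in a vertex $a$. Conjugating the generators of $\Gamma_2$ by $\Delta_{ab}^{\pm1}$, respectively $a^{\pm1}$, gives a new Artin generating set [BMMN]. These moves are *edge twists* and *vertex twists*. For thick blocks $B,B'$, a *twist isomorphism* $A_B\to A_{B'}$ is an isomorphism taking $V(B)$ to a set obtained from $V(B')$ by edge twists.

Two vertices lie in the same *odd class* if a path of odd-labelled edges joins them, or equivalently if they are conjugate. An odd class is *branching* if it contains a cut vertex. A *flag at* an odd class $\alpha$ is a pair $(B,\alpha)$, where $B$ is a block meeting $\alpha$.

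**Definition.** Suppose the odd classes of $\Gamma$ and $\Gamma'$ are coloured. Flags $(B,\alpha)$ and $(B',\alpha')$ are *alike* if $\alpha,\alpha'$ have the same colour and one of the following holds:

- $B,B'$ are bridges whose ends carry the same set of colours (labels are ignored);
- $B,B'$ are thick, and some twist isomorphism $A_B\to A_{B'}$ preserves the colours of conjugacy classes of generators and takes $\alpha$ to $\alpha'$.

The graphs are *bisimilar* if there is a colouring, using the same colours on both, with the following property. Whenever classes $\alpha,\alpha'$ of either graph have the same colour, both or neither are branching, and every flag at $\alpha$ is alike to a flag at $\alpha'$.

This is decidable, because an edge twist changes a graph only by regluing along an odd edge with its ends exchanged.

A *reflection* is a conjugate of a standard generator. Let $\Theta_\Gamma$ be the bipartite graph joining each reflection to the conjugates of edge subgroups $A_{ab}$ that contain it. An isomorphism of such graphs is *type-preserving* if it sends reflections to reflections.

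**Theorem A.** *The following are equivalent.*

1. *$A_\Gamma$ and $A_{\Gamma'}$ are quasi-isometric.*
2. *There is a type-preserving isomorphism $\Theta_\Gamma\to\Theta_{\Gamma'}$.*
3. *$\Gamma$ and $\Gamma'$ are bisimilar.*

*In particular, if $\Gamma$ has no cut vertex, then $A_\Gamma$ and $A_{\Gamma'}$ are quasi-isometric if and only if they are isomorphic.*

Cut vertices bring flexibility. For instance, gluing $k\ge2$ copies of a graph at a chosen vertex gives quasi-isometric groups for all $k$.

Theorem A settles the classification for all large-type graphs. A single vertex gives $\mathbb Z$. A single edge gives a group quasi-isometric to $F_2\times\mathbb Z$, unlike the groups in Theorem A, which contain Morse elements [V3, Si]. For disconnected graphs, the set of quasi-isometry types of the components with an edge is a complete invariant [PW].

The next theorem proves Conjectures 1.3 and 1.10 of [HOV]. The excluded triangle gives a finite-index subgroup of a mapping class group, whose rigidity is known.

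**Theorem B.** *Suppose $\Gamma$ is not the $(3,3,3)$ triangle. The following are equivalent.*

1. *$\Gamma$ is twistless.*
2. *$\operatorname{Aut}(I_\Gamma)$ is locally compact.*
3. *Every self-quasi-isometry of $A_\Gamma$ is at bounded distance from an automorphism of $C_\Gamma$.*

*In this case $\operatorname{QI}(A_\Gamma)\cong\operatorname{Aut}(I_\Gamma)\cong\operatorname{Aut}(C_\Gamma)$, and every finitely generated group quasi-isometric to $A_\Gamma$ is virtually isomorphic to a uniform lattice in $\operatorname{Aut}(C_\Gamma)$.*

*Moreover, $\Gamma$ is twistless and star rigid if and only if $\operatorname{Aut}(I_\Gamma)$ is discrete, if and only if every self-quasi-isometry is at bounded distance from an automorphism of $A_\Gamma$.*

**Corollary.** *Let $\Gamma$ be twistless and contain no $(3,3,3)$ triangle. Every countable group measure equivalent to $A_\Gamma$ is virtually a lattice in $\operatorname{Aut}(C_\Gamma)$. If $\Gamma$ is star rigid, such a group is virtually isomorphic to $A_\Gamma$, and any free ergodic probability-preserving action stably orbit equivalent to such an action of $A_\Gamma$ is virtually conjugate to it. If in addition $\Gamma$ is not complete, the same holds for stable $W^*$-equivalence.*

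If $ab$ is an even leaf and $b$ has valence one, the *leaf inversion* replaces $b$ by $(aba)^{-1}$. The *global inversion* inverts every generator.

**Theorem C.** *Every Artin generating set of $A_\Gamma$ is obtained from $V(\Gamma)$ by conjugations, edge and vertex twists, leaf inversions and the global inversion. The group $A_\Gamma$ is chunk rigid. If $\Gamma$ is twistless, then $\operatorname{Out}(A_\Gamma)\cong\operatorname{Aut}(\Gamma)\times\mathbb Z/2$.*

Here $\operatorname{Aut}(\Gamma)$ is the group of label-preserving automorphisms. Theorem C extends Crisp's description of isomorphisms to graphs with triangles. It also makes the theorems of [J1, J2] unconditional: $\operatorname{Out}(A_\Gamma)$ is virtually of type F and satisfies the Tits alternative.

### Method

The strategy proposed in [HOV, Conjecture 1.21] is to control every copy of $\Gamma$ inside $\Theta_\Gamma$. We neither prove nor use that statement. We consider only the cycles of $\Theta_\Gamma$ that are not sums, modulo $2$, of shorter cycles. This condition is invariant under isomorphisms, and it forces equality in a Gauss–Bonnet inequality. The equality case shows that the cycle lies in one fundamental domain (§3). A cohomological argument assembles these cycles (§4), and Theorems B and C follow (§5). Theorem A is proved in §§6–7.

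## 2. Preliminaries

Let $\operatorname{ht}:A\to\mathbb Z$ send every generator to $1$. Subsets of $V(\Gamma)$ generate Artin subgroups, and $A_X\cap A_{X'}=A_{X\cap X'}$ [vdL]. The centre of $A_{ab}$ is generated by $z_{ab}$, which is $\Delta_{ab}$ for even $m_{ab}$ and $\Delta_{ab}^2$ for odd $m_{ab}$.

### The Deligne complex

The complex $D=D_\Gamma$ realises the poset of elements $g$, *standard lines* $g\langle a\rangle$ and *dihedral cosets* $gA_{ab}$. These are its vertices of types $0$, $1$ and $2$. Let $E$ be the graph spanned by the vertices of types $1$ and $2$. The *reflection of* $g\langle a\rangle$ is $gag^{-1}$. We use the following facts; see also [HOV, §2].

**(D1)** $D$ is CAT(0) for a piecewise Euclidean metric in which triangles have angle $\pi/2m_{ab}$ at $gA_{ab}$. The link of this vertex has girth $4m_{ab}$ [AS, CD].

**(D2)** The fixed set of a reflection $r$, and of each nontrivial power of $r$, is a convex subtree $T_r\subset E$. Every other nontrivial elliptic element fixes just one point, a dihedral coset. The latter applies to nontrivial powers of $z_{ab}$ [Cr, Lemma 8].

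A standard line, together with all edges of $E$ at it, lies in exactly one tree $T_r$. By convexity, distinct trees meet in at most one point, a dihedral coset.

We identify dihedral cosets with their stabilisers. Then $r$ and $v$ are adjacent in $\Theta=\Theta_\Gamma$ exactly when $v\in T_r$. The graph $\Theta$ is connected and has no $4$-cycles. Its vertices of valence one are the conjugates of tips of even leaves. Deleting them gives a graph $\Theta^\circ$, called $I^{TD}_\Gamma$ in [HOV].

Put $Z_r=\langle r\rangle$ for a reflection $r$, and let $Z_v$ be the centre of $\operatorname{Stab}(v)$ for a dihedral coset $v$. The map $p\mapsto Z_p$ embeds $\Theta^\circ$ as a full subgraph of $I_\Gamma$. Our input on quasi-isometries is the following.

**(Q)** A quasi-isometry $q:A_\Gamma\to A_{\Gamma'}$ induces an isomorphism $I_\Gamma\to I_{\Gamma'}$, which sends a vertex $Z$ to the vertex at finite Hausdorff distance from $q(Z)$. This is [HO, Theorems 10.11 and 10.16], as formulated in [HOV, §6]. If neither graph is the $(3,3,3)$ triangle, every isomorphism $I_\Gamma\to I_{\Gamma'}$ takes $\Theta_\Gamma^\circ$ onto $\Theta_{\Gamma'}^\circ$ [HOV, Corollary 4.18].

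### The planar tree of an edge group

Let $H=A_{ab}$, $m=m_{ab}$ and $\Delta=\Delta_{ab}$. The cosets $\pi(g)=g\langle\Delta\rangle$ are the edges of an $m$-regular tree $Y_m$ on which $H$ acts ([Be]; see [BMV, §2.4]). The edges at the two ends of $\pi(g)$ are
$$\pi(g),\pi(ga),\pi(gab),\dots\qquad\text{and}\qquad\pi(g),\pi(gb),\pi(gba),\dots$$
These sequences have period $m$, so they give a cyclic order at each vertex. Embed $Y_m$ properly in the plane so that passing to the next edge is the sharpest left turn.

Each standard line of $H$ then maps bijectively onto the edges of a *boundary line*, meaning the boundary of a complementary region. The region lies to the left of the positive direction. The image is the axis of the reflection of the standard line. Two standard lines have the same image exactly when they differ by right multiplication by a power of $\Delta$, and then they have the same reflection.

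Thus the neighbours of $H$ in $\Theta$ correspond bijectively to the regions. The two regions along $\pi(g)$ are $gag^{-1}$ and $gbg^{-1}$.

### Chambers

For a subgraph $\Lambda\subset\Gamma$, let $\Lambda_g\subset\Theta$ be the copy of its barycentric subdivision with vertices $gag^{-1}$ and $gA_{ab}$, where $a$ and $ab$ range over $\Lambda$. We call $\Gamma_g$ a *chamber*.

**Lemma 2.1.**

1. *If $\Gamma_h$ contains $gA_{ab}$ and $gA_{ac}$, with $b\ne c$, then $h\in g\langle a\rangle$.*
2. *$\Gamma_h$ contains the subdivided edge $(ab)_g$ if and only if $h\in g\langle\Delta_{ab}\rangle$.*
3. *A cycle of $\Theta$ lies in at most one chamber.*
4. *Distinct nonadjacent vertices of $\Gamma$ have no common neighbour in $\Theta$.*

*Proof.* We have $gA_e\in\Gamma_h$ exactly when $h\in gA_e$. Intersecting edge groups gives (1) and (3). Two regions of $Y_m$ share at most one edge, which gives (2). For (4), pass to the Coxeter group. Nonadjacent generators generate an infinite group there, whereas edge groups have finite image. ∎

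## 3. Relevant cycles

Cycles are embedded, and $Z_1$ denotes the cycle space over $\mathbb F_2$. As in graph theory [Vi], a cycle is *relevant* if it is not a sum of strictly shorter cycles. By induction, every cycle is a sum of relevant cycles of no greater length. A relevant cycle is isometrically embedded, since a shortcut splits it into two shorter closed walks. In particular it has no chord.

**Theorem 3.1.** *The relevant cycles of $\Theta$ are exactly the cycles $c_g$, where $g\in A$ and $c$ is a relevant cycle of $\Gamma$.*

Gauss–Bonnet arguments for cycles of the trees $T_r$ appear in [V2, BMV]. The case of three trees is due to Vaskou [V2], and Step 4 is a counting version of his argument with arrows.

*Proof.* Let $\kappa:E\to\Theta$ fix the dihedral cosets and send each standard line to its reflection. For a cycle $\gamma=(r_1,v_1,\dots,r_n,v_n)$ of $\Theta$, let $\hat\gamma$ be the concatenation of the segments $[v_{i-1},v_i]\subset T_{r_i}$. Then $\kappa_*\hat\gamma=\gamma$ in $Z_1(\Theta)$.

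**Step 1: a disc.** Suppose $\gamma$ is relevant. It is isometrically embedded, so nonconsecutive trees $T_{r_i}$ are disjoint. Hence $\hat\gamma$ is embedded and bounds a reduced disc diagram $M\to D$, with $M$ homeomorphic to a disc. Reducedness means that the maps on links are immersions. Call the boundary vertices $v_1,\dots,v_n$ the *corners*.

Erase the type $0$ vertices of $M$ and their edges. This divides $M$ into *faces*. A face $F$ surrounds an element $g_F$, and its boundary reads a closed walk $w_F$ in $\Gamma$ without backtracking, of length $k_F\ge3$. We have
$$\gamma=\sum_F (w_F)_{g_F}\quad\text{in }Z_1(\Theta).\tag{1}$$

**Step 2: curvature.** Let $d(u)$ be the number of face angles at a vertex $u$. Assign the value $\pi$ to angles at type $1$ vertices and $\pi/3$ to angles at type $2$ vertices. The Gauss–Bonnet formula, in units of $\pi/3$, reads
$$2n-6=\sum_F(2k_F-6)+\sum_u\varepsilon(u),\tag{2}$$
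where $\varepsilon$ is as follows.

| Vertex $u$ | $\varepsilon(u)$ |
|---|---|
| type 1, interior | $3d(u)-6$ |
| type 1, boundary | $3d(u)-3$ |
| type 2, interior | $d(u)-6$ |
| type 2, boundary, not a corner | $d(u)-3$ |
| corner | $d(u)-1$ |

Every term is nonnegative. In the first row $d\ge2$, because the diagram is reduced. In the third row $d\ge2m$ by (D1), where $m$ is the label at $u$. In the fourth row $d\ge m$, because the boundary there is a geodesic in a convex tree and so makes a CAT(0) angle of at least $\pi$.

By (1) and relevance, there is a face $P$ such that $w_P$ is not a sum of cycles of length less than $n$. In particular $k_P\ge n$. Equation (2) now gives:

- $k_P=n$, so $w_P$ is a relevant cycle of $\Gamma$;
- every other face has $k_F=3$;
- every $\varepsilon(u)$ vanishes, so all type $2$ vertices other than corners have label $3$.

In particular, type $1$ vertices have valence two. We regard them as midpoints of *sides*. It remains to show that $P$ is the only face. Suppose it is not.

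**Step 3: $n\ge4$.** The face $P$ shares a side with a triangle $F$. Along this side, both $w_P$ and $w_F$ read a path $a,b,c$ in $\Gamma$. Since $w_F$ has length three, $a$ and $c$ are adjacent. This is a chord of $w_P$, a contradiction.

**Step 4: $n=3$.** All faces are triangles. The elements $g_F$ of two faces sharing a side differ by a nontrivial power of a generator, so they have different heights. Call an angle of a face *extremal* if it lies between two interior sides, and the faces across these sides are both higher or both lower.

We use the representation of $\langle a,b\mid aba=bab\rangle$ given by $a\mapsto\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $b\mapsto\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$.

*A boundary vertex has no extremal angle.* This is clear at corners. At any other type $2$ boundary vertex, the three faces have elements $g$, $gb^p$, $gb^pa^q$. The two boundary sides lie in the same tree, so $b^pa^q$ conjugates $b$ to $a$. It therefore sends the fixed vector $(0,1)$ of $b$ to a multiple of $(1,0)$. The image is $(q,1-pq)$. Thus $pq=1$, and the heights are monotone.

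*An interior vertex has at most two extremal angles.* Its six faces give a relation $a^{p_1}b^{p_2}a^{p_3}b^{p_4}a^{p_5}b^{p_6}=1$ with nonzero exponents. Compare the matrices of $a^{p_1}b^{p_2}a^{p_3}$ and $b^{-p_6}a^{-p_5}b^{-p_4}$, and use cyclic symmetry. With indices modulo $6$, this gives
$$p_ip_{i+1}=p_{i+3}p_{i+4},\qquad -p_{i+4}=p_i+p_{i+2}-p_ip_{i+1}p_{i+2}.$$
Extremal angles correspond to sign changes in $(p_i)$. By the first identity these occur in opposite pairs. Suppose two were consecutive, say $p_1p_2<0$ and $p_2p_3<0$. The second identity gives $|p_5|>|p_2|$, and the two opposite sign changes give $|p_2|>|p_5|$. Hence there is at most one opposite pair.

Now let $M$ have $x$ interior type $2$ vertices, and $y$ boundary type $2$ vertices other than corners. Counting angles shows that it has $2x+y+1$ faces. It has $y+3$ boundary sides. The three corners lie in three different faces, each with two boundary sides, so at most $y$ faces have a boundary side. Thus at least $2x+1$ faces have none. Each of these has an extremal angle, since two of its three neighbours are both higher or both lower. But there are at most $2x$ extremal angles, a contradiction.

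**Step 5: the converse.** The map $\kappa_*:Z_1(E)\to Z_1(\Theta)$ is onto. It is also injective. Indeed, suppose $\kappa_*\xi=0$, and let $\xi_r$ be the part of $\xi$ in $T_r$. It has even valence at each standard line because $\xi$ does. Its valence at a dihedral coset $v$ is, modulo $2$, the coefficient of the edge $rv$ in $\kappa_*\xi$. So $\xi_r\in Z_1(T_r)=0$.

Compose $\kappa_*^{-1}$ with the projection of $E$ to $A\backslash E$, which is the subdivision of $\Gamma$. This gives a linear map $\rho:Z_1(\Theta)\to Z_1(\Gamma)$ with $\rho(c_g)=c$. If $c_g$ is a sum of shorter cycles, it is a sum of shorter relevant cycles, and each of these lies in a chamber. Applying $\rho$ shows that $c$ is not relevant. ∎

In particular, $gA_e$ lies on a cycle of $\Theta$ if and only if $e$ is not a bridge.

## 4. Isomorphisms of $\Theta$

**Lemma 4.1.** *Let $v_i$, for $i\in\mathbb Z/k$ and $k\ge2$, be distinct neighbours of a reflection $r$. Suppose $\Gamma_{g_i}$ contains $v_{i-1}$, $r$ and $v_i$. Then all the $g_i$ lie on one standard line, whose reflection is $r$.*

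*Proof.* Let $x_i$ be the standard line through $g_i$ with reflection $r$. Then $v_0,x_1,v_1,x_2,\dots$ is a closed walk in the tree $T_r$ which visits each $v_i$ once. It must leave $v_i$ along the edge by which it arrived. So $x_i=x_{i+1}$. ∎

For a vertex $p$ of $\Theta$, define a graph $L(p)$ on the neighbours of $p$. Two of them are joined if they are the neighbours of $p$ along some relevant cycle.

**Lemma 4.2.** *If $\Gamma$ is not a tree, every isomorphism $\Theta^\circ_\Gamma\to\Theta^\circ_{\Gamma'}$ is type-preserving.*

*Proof.* Let $r$ be a reflection of either group. By Theorem 3.1 and Lemma 4.1, the vertices of any cycle in $L(r)$ lie in one chamber. So these cycles have bounded length.

Let $e$ be an edge on a relevant cycle of $\Gamma$. In $L(A_e)$, any two regions of the planar tree that share an edge are adjacent. The regions surrounding a large finite subtree therefore form a long cycle. Hence the vertex $A_e$ is not sent to a reflection. The graphs are connected and bipartite, so the lemma follows. ∎

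The next lemma is pure graph theory. Let $\mathcal C$ be a set of cycles spanning $Z_1(\Lambda)$, where $\Lambda$ is a finite connected graph. For a vertex $a$, define a multigraph $L_a$ whose vertices are the edges of $\Lambda$ at $a$. Each $c\in\mathcal C$ through $a$ gives an edge of $L_a$, joining the two edges of $c$ at $a$.

**Lemma 4.3.**

1. *$L_a$ is connected if and only if $a$ is not a cut vertex.*
2. *Suppose $\Lambda$ is twistless. If a function on $\mathcal C$ is constant along every cycle of every $L_a$, including cycles of length two, then it is constant.*

*Proof.* An $\mathbb F_2$-valued $1$-cochain vanishing on every $c\in\mathcal C$ is a coboundary.

(1) The indicator of a component of $L_a$ is such a cochain, and it vanishes on $\Lambda-a$. If $\Lambda-a$ is connected, it is therefore constant on the edges at $a$. The converse is clear.

(2) Fix an edge $e=ab$. Every component of $L_a-e$ is joined to $e$. Any two edges of $L_a$ joining it to $e$ lie on a common cycle, so they have the same value. Give this value to the vertices of the component, which are edges of $\Lambda$. Do the same at $b$.

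Let $t$ be the value of some member of $\mathcal C$ through $e$. Let $\varphi$ be the indicator of the edges of $\Lambda$ that received the value $t$. If $c\in\mathcal C$ contains $e$, its two edges next to $e$ both received the value of $c$. If $c$ does not contain $e$, its two edges at $a$, if any, received equal values, and likewise at $b$. In both cases $\varphi(c)=0$. So $\varphi$ is a coboundary.

It vanishes on $e$ and on the connected graph $\Lambda-\{a,b\}$. Hence it is constant on the edges between these two subgraphs. Thus all members of $\mathcal C$ through $e$ have the value $t$. By (1), all members through a given vertex have the same value. Since $\Lambda$ is connected and every edge lies on a member of $\mathcal C$, the function is constant. ∎

A *chunk* is a maximal twistless full subgraph with at least three vertices. When a graph is split along a vertex or an edge, each twistless full subgraph lies on one side. Induction on such splittings gives three standard facts:

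- every chordless cycle lies in a chunk;
- $Z_1(\Gamma)$ is the direct sum of the cycle spaces of the chunks;
- the incidence graph of chunks and non-bridge edges is a forest, with one tree for each thick block.

In particular, the relevant cycles of $\Gamma$ lying in a chunk span its cycle space, and distinct chunks share at most one edge.

For the rest of this section, let $\psi:\Theta_\Gamma\to\Theta_{\Gamma'}$ be a type-preserving isomorphism.

**Proposition 4.4.** *Let $\Lambda$ be a chunk of $\Gamma$ and $P$ a left coset of $A_\Lambda$. There are a chunk $\Lambda'$ of $\Gamma'$, a left coset $P'$ of $A_{\Lambda'}$ and a bijection $f:P\to P'$ such that*
$$\psi(\Lambda_h)=\Lambda'_{f(h)}\qquad(h\in P).$$
*These identifications preserve labels. The map $f$ induces an isomorphism of the Deligne complexes of the two cosets, which agrees with $\psi$ on dihedral cosets.*

*Proof.* Fix $h\in P$, and let $\mathcal C$ be the set of relevant cycles of $\Gamma$ in $\Lambda$. For $c\in\mathcal C$, Theorem 3.1 shows that $\psi(c_h)$ is relevant. So it lies in a unique chamber $\Gamma'_{g(c)}$.

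Suppose $c_1,\dots,c_k$ form a cycle in $L_a$, with $c_i$ and $c_{i+1}$ meeting at the edge $e_i$. Apply Lemma 4.1 to $\psi(hah^{-1})$ and its neighbours $\psi(hA_{e_i})$. It shows that $g(c_i)^{-1}g(c_{i+1})$ is a power of a generator. Both chambers contain $\psi((e_i)_h)$, so by Lemma 2.1(2) this element is also a power of some $\Delta_{e'}$. By (D2) it is trivial. Lemma 4.3 now shows that $g(c)$ is independent of $c$. Call it $f(h)$.

Thus $\psi(\Lambda_h)=\Lambda'_{f(h)}$ for a subgraph $\Lambda'$. It is full by Lemma 2.1(4), and it is twistless, so it lies in a chunk $\Lambda''$. By the same argument, $\psi^{-1}(\Lambda''_{f(h)})$ is the copy of a twistless full subgraph in some chamber. That chamber is $\Gamma_h$, by Lemma 2.1(3). Maximality of $\Lambda$ gives $\Lambda'=\Lambda''$.

Now let $h'\in h\langle a\rangle$ with $a\in\Lambda$. Since $a$ has valence at least two in $\Lambda$, the graphs $\Lambda_h$ and $\Lambda_{h'}$ share a path $v,r,v'$, where $r$ is a reflection. The chunks of $\Gamma'$ obtained from $h$ and $h'$ therefore share two edges, so they coincide. By Lemma 2.1(1), $f(h')$ lies on the standard line through $f(h)$ with reflection $\psi(r)$.

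Hence $\Lambda'$ is independent of $h$, and $f$ maps $P$ into one coset $P'$, taking standard lines into standard lines. The same construction for $\psi^{-1}$ gives its inverse. A dihedral coset $v\subset P$ equals $\{h\in P:v\in\Lambda_h\}$, so $f(v)=\psi(v)$. Thus $f$ induces an isomorphism of Deligne complexes. Labels are preserved because they are determined by the girths of links. ∎

**Proposition 4.5.** *For each thick block $B$ of $\Gamma$ there are a thick block $B'$ of $\Gamma'$ and $g\in A_{\Gamma'}$ such that the map $s\mapsto g^{-1}\psi(s)g$, for $s\in V(B)$, extends to a twist isomorphism $A_B\to A_{B'}$.*

*Proof.* For each chunk $\Lambda\subset B$, write $\psi(\Lambda_1)=\Lambda'_{g_\Lambda}$. For each edge $e\subset B$, let $e'$ be the edge such that $\psi(A_e)$ is a coset of $A_{e'}$.

By Lemma 2.1(2), the copies of chunks containing the subdivided edge $e_1$ are the graphs $\Lambda_h$ with $e\subset\Lambda$ and $h\in\langle\Delta_e\rangle$. The same description holds for $\psi(e_1)$, and $\psi$ matches the two collections. Apply Proposition 4.4 to $\psi$ and $\psi^{-1}$. It shows that two members are copies of the same chunk exactly when their images are. So $\Lambda\mapsto\Lambda'$ is a bijection from the chunks containing $e$ to those containing $e'$.

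The map from the incidence tree of $B$ to the incidence forest of $\Gamma'$ is thus locally bijective. It is therefore an isomorphism onto the tree of a thick block $B'$.

Root this tree at a chunk $\Omega'$ and put $g=g_\Omega$. Start from the generating set $gV(B')g^{-1}$ and work outwards. If $\Lambda'$ meets its parent chunk $\Pi'$ in $e'$, then $g_\Lambda=g_\Pi\Delta_{e'}^k$ for some $k$. Conjugate $\Lambda'$ and all its descendants by $g_\Pi\Delta_{e'}^kg_\Pi^{-1}$. This is a power of an edge twist of the current generating set.

At the end, each $\Lambda'$ has been conjugated by $g_\Lambda$. The resulting Artin generating set of $gA_{B'}g^{-1}$ is $\psi(V(B))$, and $\psi$ identifies $B$ with its labelled graph. ∎

## 5. Rigidity and automorphisms

### Proof of Theorem B and the Corollary

Suppose $\Gamma$ is twistless. Then $\Theta=\Theta^\circ$, and $\Gamma$ is its only chunk. The natural map $\operatorname{Aut}(D)\to\operatorname{Aut}(\Theta)$ is injective [HOV, Lemma 5.27]. It is onto by Lemma 4.2 and Proposition 4.4, since a reflection is determined by any two of its neighbours. Together with [HOV, Proposition 5.26], this gives
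$$\operatorname{Aut}(C_\Gamma)\cong\operatorname{Aut}(D)\cong\operatorname{Aut}(\Theta).\tag{3}$$
This isomorphism factors as
$$\operatorname{Aut}(C_\Gamma)\to\operatorname{QI}(A)\to\operatorname{Aut}(I_\Gamma)\to\operatorname{Aut}(\Theta).$$
The last two maps are injective [HOV, Proposition 6.2 and Lemma 6.3], so all three are isomorphisms. An automorphism fixing the finite graph $\Gamma_g$ fixes $g$. Hence $\operatorname{Aut}(I_\Gamma)\to\operatorname{Aut}(C_\Gamma)$ is continuous. A continuous isomorphism of Polish groups is a homeomorphism. This proves conditions 2 and 3.

The second isomorphism in (3) is the conclusion of [HOV, Theorem 5.28]. Propositions 6.6, 6.9, 6.14, 6.15 and 6.19 of [HOV] use their hypothesis that $\Gamma$ is "fundamental" only through this conclusion. They therefore apply to every twistless graph under their other hypotheses. They give the lattice statement, the assertions for star rigid graphs, and the Corollary, which rests on [HH]. If $\Gamma$ is twistless but not star rigid, then $\operatorname{Aut}(C_\Gamma)$ is not discrete [HOV, Lemma 6.4]. In that case $\operatorname{QI}(A)$ is uncountable, whereas $\operatorname{Aut}(A)$ is countable.

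The necessity of being twistless was observed in [HOV]. We include an argument. Suppose $\Gamma$ splits as $\Gamma_1\cup\Gamma_2$ along a vertex or an edge $\Gamma_0$, and let $w$ generate the centre of $A_{\Gamma_0}$. The subgroup $A_{\Gamma_0}$ divides the Cayley graph into two sides, corresponding to the halves of the Bass–Serre tree. Let $f$ be the identity on $A_{\Gamma_0}$ and on the first side, and left multiplication by $w$ on the second. Since $w$ is central in $A_{\Gamma_0}$, this is a bi-Lipschitz bijection.

The map $f$ has an infinite orbit on dihedral cosets, by (D2). If $\Gamma_0$ is an edge, take $A_e$ for another edge $e$ of $\Gamma_2$. If $\Gamma_0=\{a\}$, take $bA_{ac}$ for edges $ab\subset\Gamma_2$ and $ac\subset\Gamma_1$. This coset is not in $T_a$, since $\Theta$ has no $4$-cycles.

Each vertex of $I_\Gamma$ is conjugate into the group of an edge or a triangle [HOV, Proposition 2.16], so it fixes a vertex of the Bass–Serre tree. Hence any finite subset of $I_\Gamma$ is fixed pointwise by a conjugate of $f$, supported on a distant half-tree. So no pointwise stabiliser of a finite set is compact, and condition 2 fails.

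Choose the finite set to be $\{A_{st},A_{tu},sA_{tu}\}$, for a path $s,t,u$ in $\Gamma$. The stabilisers of these cosets intersect trivially. So the elements within distance one of all three form a finite nonempty set. An automorphism of $C_\Gamma$ preserving the three cosets thus has finite orbits on vertices, and hence on dihedral cosets. So condition 3 fails.

Finally, we may apply conjugates of $f$ on any subfamily of an infinite family of disjoint half-trees. Thus $\operatorname{QI}(A)$ is uncountable, and it does not come from $\operatorname{Aut}(A)$. ∎

### Proof of Theorem C

Put $S=V(\Gamma)$, and let $U$ be an Artin generating set. Its graph is of large type [MV], and it is connected with at least three vertices [V1]. The conjugates of edge groups are the same for $S$ and $U$ [V1, Corollary 4.18].

**After inversions, $U$ and $S$ have the same reflections.** Suppose $u\in U$ has valence at least two. Then $\langle u\rangle$ is the intersection of the stabilisers of two dihedral cosets. By (D2), $u$ or $u^{-1}$ is a reflection. After the global inversion if necessary, one such $u$ is a reflection.

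Let $u\in U$ be a reflection and $u'$ a neighbour. If their label is odd, $u'$ is conjugate to $u$. If it is $2k$, we may conjugate so that $\langle u,u'\rangle=A_{ab}$ and $u=a$. Here $m_{ab}=2k$, since an edge group determines its label. With $x=ab$, we have $A_{ab}=\langle a,x\mid[a,x^k]\rangle$. Up to conjugation, every automorphism of this group has the form $x\mapsto x^{\pm1}$, $a\mapsto a^{\pm1}x^j$ [GHMR, Theorem D]. Considering the abelianisation, we see that $(u,u')$ is conjugate to $(a,b)$ or to $(a,(aba)^{-1})$.

In the second case $\operatorname{ht}(u')=-3$. So $u'$ has valence one, and a leaf inversion turns it into a reflection. By connectedness we may assume that $U$ consists of reflections. It meets every conjugacy class of reflections, because these classes form a basis of the abelianisation. Thus $S$ and $U$ define the same graph $\Theta$.

**Twists.** If $\Gamma$ has no cut vertex, apply Proposition 4.5 to the identity of $\Theta$. It shows that $S$ is obtained by edge twists from a conjugate of a block of $U$. This block generates $A$, so it is all of $U$.

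Hence thick blocks have the *strong twist property*: Artin generating sets with the same reflections are related by twists and conjugations. Single edges have it too [JMS, Corollary E]. By [JMS, Theorem D], a connected graph has this property if its blocks do and its cliques have the vertex ribbon property. The latter holds in large type by [Go], as noted in [JMS]. This proves the first assertion.

**Outer automorphisms.** A twistless graph admits no twists or leaf inversions. So its automorphism group is generated by conjugations, graph automorphisms and the global inversion. Conjugations preserve height, and an element conjugating $S$ to itself is trivial by Lemma 2.1(3). This gives the formula for $\operatorname{Out}(A)$.

**Chunk rigidity.** This consists of two conditions [J1]. The first is that the conjugates of the groups of chunks and bridges do not depend on the Artin generating set. Inversions do not change these groups. So this follows from Proposition 4.4 and the remark after Theorem 3.1. The second is that these groups have finite outer automorphism group, except for even bridges. We have just proved this for chunks, and it is known for odd bridges [GHMR]. ∎

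## 6. Quasi-isometric groups have bisimilar graphs

To pass from $\Theta^\circ$ to $\Theta$, we must detect even leaves geometrically. We use the fact that if two subgroups intersect trivially, each meets every bounded neighbourhood of the other in a finite set.

Say that a vertex $p\in\Theta^\circ$ *cuts* if the following holds for some $R$. After deleting the $R$-neighbourhood of $Z_p$ from the Cayley graph, the ends of the groups $Z_{p'}$, for $p'$ adjacent to $p$ in $\Theta^\circ$, do not all lie in one component. The isomorphisms induced by quasi-isometries in (Q) preserve this property.

**Lemma 6.1.** *Every conjugate of a cut vertex of $\Gamma$ cuts. A dihedral coset $gA_e$ cuts if and only if $e$ is an even leaf.*

*Proof.* Let $a$ be a cut vertex, with neighbours $b,c$ in different components of $\Gamma-a$. Then $\langle a\rangle$ separates the ends of $\langle z_{ab}\rangle$ from those of $\langle z_{ac}\rangle$. This proves the first statement.

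Let $v=A_{ab}$, with label $m$. Suppose first that $ab$ is an even leaf with tip $b$. Fix a vertex $o\in Y_m$. The axes of the conjugates of $a$ partition the edges of $Y_m$. Exactly $m/2\ge2$ of them pass through $o$, and they pair off the branches at $o$.

For $g\in A_{ab}$, let $\chi(g)$ be the pair of branches containing $\pi(g)$. This function is constant on each line $g\langle a\rangle$. Since $A=A_{ab}*_{\langle a\rangle}A_{\Gamma-b}$, each component of the complement of $A_{ab}$ in the Cayley graph is adjacent to just one such line. Extend $\chi$ over the component by its value on that line. Then $\chi$ changes only along edges whose ends lie over edges at $o$. These lie in a bounded neighbourhood of $Z_v$. The standard lines over two different axes through $o$ have different values, so $v$ cuts.

Suppose now that $ab$ is not an even leaf, and delete the $R$-neighbourhood of $Z_v$. Each neighbour $r$ of $v$ fixes another dihedral coset $v'$. The group $\operatorname{Stab}(v')$ is one-ended and meets $Z_v$ trivially. So the two ends of $\langle r\rangle$ lie in the same component.

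The points of $A_{ab}$ within $R+m$ of $Z_v$ project into a finite subtree $K\subset Y_m$. Consider a branch leaving $K$. Its preimage under $\pi$ is connected by steps of length at most $m$, so it lies in one component. These branches are cyclically ordered, and any two consecutive ones contain the two ends of a boundary line. Hence all their preimages lie in the same component, and $v$ does not cut. ∎

**Proof of Theorem A, (1)$\Rightarrow$(2).** If one graph is the $(3,3,3)$ triangle, so is the other [HOV, Theorem 1.11]. Otherwise (Q) gives an isomorphism $\psi:\Theta_\Gamma^\circ\to\Theta_{\Gamma'}^\circ$ matching the vertices that cut.

The graph $\Theta$ is obtained from $\Theta^\circ$ by attaching countably infinitely many vertices of valence one to each coset of an even leaf. So if $\psi$ is type-preserving, it extends to $\Theta$ by Lemma 6.1.

Suppose $\psi$ exchanges types. By Lemma 4.2 both defining graphs are trees, so all reflections in both graphs $\Theta^\circ$ cut. Hence all dihedral cosets cut, and all edges are even leaves. Both graphs $\Theta^\circ$ are trees, by Theorem 3.1. All their vertices have infinite valence, since dihedral cosets do and $\psi$ exchanges types. So they also admit a type-preserving isomorphism, and it extends as before. ∎

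**Proof of (2)$\Rightarrow$(3).** Give two reflections, from either group, the same colour if a type-preserving isomorphism of the corresponding graphs $\Theta$ takes one to the other. This colours the odd classes. By (2), both graphs use the same colours.

Colour determines whether a class $\alpha$ is branching. To see this, let $r\in\alpha$, and form the graphs $L_s$ using all relevant cycles of $\Gamma$. By Theorem 3.1, $L(r)$ is a union of copies of these graphs, ignoring multiple edges. There is one copy of $L_s$ on the neighbours of each standard line $g\langle s\rangle\in T_r$, and every $s\in\alpha$ occurs. Since $T_r$ is a tree, $L(r)$ is connected exactly when all these $L_s$ are. By Lemma 4.3(1), this means that $\alpha$ is not branching.

Let $(B,\alpha)$ be a flag, and let $\alpha'$ have the colour of $\alpha$. Choose $a\in B\cap\alpha$ and an isomorphism $\psi$ with $\psi(a)\in\alpha'$. By definition $\psi$ preserves colours. If $B$ is thick, Proposition 4.5 gives an alike flag at $\alpha'$.

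If $B$ is a bridge, the vertex $A_B$ lies on no cycle. So $\psi(A_B)$ is a coset of $A_{B'}$ for a bridge $B'$, which meets $\alpha'$. The colours of the ends of a bridge are the colours of the neighbours of its coset. Hence $(B,\alpha)$ and $(B',\alpha')$ are alike. ∎

## 7. Bisimilar graphs give quasi-isometric groups

We first construct maps between blocks and then assemble them. The general scheme follows [BN, CM, Ma], and the reattachment moves are in the spirit of [PW]. Maps between thick blocks preserve distances along standard lines up to a bounded error, so the maps between bridges must do the same.

### Bridges

Parametrise boundary lines at unit speed in the positive direction. For even $m$, the regions of $Y_m$ have a chequerboard colouring, which distinguishes the conjugates of the two generators.

**Lemma 7.1.** *Let $m,m'\ge3$, and choose boundary lines $\ell_0\subset Y_m$ and $\ell_0'\subset Y_{m'}$. There are a quasi-isometry $F:Y_m\to Y_{m'}$ and a bijection $\ell\mapsto\ell'$ of boundary lines, taking $\ell_0$ to $\ell_0'$, such that for suitable choices of origins*
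$$\sup_{\ell,t}\,d\big(F(\ell(t)),\ell'(t)\big)<\infty.$$
*If $m$ and $m'$ are even, the bijection respects the chequerboard partitions.*

*Proof.* A *bush* in $Y_m$ is a root vertex together with $j$ consecutive branches at it, where $1\le j\le m-2$. Its *spine* is the line joining its leftmost and rightmost ends. The spine passes through the root if $j\ge2$, and at distance one from it if $j=1$. Parametrise the spine from left to right, with $0$ at the vertex nearest the root.

The rest of the bush lies on one side of the spine. It consists of one bush rooted at each nonzero integer, and at most one rooted at $0$. Number these bushes in order by $\mathbb Z$, so that the root of the $i$th is within distance one of the point $i$.

Start with $\sigma_\emptyset=\ell_0$, which carries a bush at each vertex, and iterate. This gives spines $\sigma_w$ indexed by the finite sequences $w$ of integers, with
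$$d\big(\sigma_{wi}(0),\sigma_w(i)\big)\le2.\tag{4}$$
A chain of nested bushes with the same root loses two branches at each step, so it has length less than $m$. It follows that every vertex lies on a spine, and that the spines through it form a chain of length at most $m$. Every edge either lies on a spine or joins $\sigma_{wi}(0)$ to $\sigma_w$.

Do the same in $Y_{m'}$, and put $F(\sigma_w(t))=\sigma'_w(t)$. By (4) and the bound on chains, $F$ is well defined up to bounded error and is coarsely Lipschitz. By symmetry it has a coarsely Lipschitz quasi-inverse.

Every boundary line other than $\ell_0$ bounds the region between the bushes $wi$ and $w(i+1)$, for a unique pair $(w,i)$. It consists of the right half of $\sigma_{wi}$, the left half of $\sigma_{w(i+1)}$, and a segment of length at most four. Match the lines with the same pair $(w,i)$. This respects orientations and gives the required bound.

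If $m$ is even, all the numbers $j$ are even. The colour of the region $(w,i)$, relative to that of $\ell_0$, then depends only on the parity of the length of $w$. This proves the last statement. ∎

The next lemma makes all standard lines horizontal. A similar use of quasimorphisms appears in [HMS].

**Lemma 7.2.** *There is a function $\eta:A_{ab}\to\mathbb R$ such that $(\pi,\eta):A_{ab}\to Y_m\times\mathbb R$ is a quasi-isometry, $\eta(gz_{ab})=\eta(g)+1$, and $\eta$ has uniformly bounded oscillation on standard lines.*

*Proof.* The group acts properly and cocompactly on $Y_m\times\mathbb R$, translating the second factor by $\operatorname{ht}$. So $(\pi,\operatorname{ht})$ is a quasi-isometry.

For an edge $e$, follow the geodesic edge path from $\pi(1)$ to $e$. Let $u(e)$ be the number of sharpest left turns minus the number of sharpest right turns. These two kinds of turn are different because $m\ge3$. The values of $u$ on adjacent edges differ by at most two.

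A boundary line makes only sharpest left turns in the positive direction, and only sharpest right turns in the negative direction. Hence $u(\pi(gs^n))-u(\pi(g))-n$ is bounded independently of $g$, $n$ and $s\in\{a,b\}$. Put
$$\eta(g)=\frac{\operatorname{ht}(g)-u(\pi(g))}{\operatorname{ht}(z_{ab})}.$$
Then $(\pi,\eta)$ differs from $(\pi,\operatorname{ht})$ by a Lipschitz shear and a rescaling, and it has the stated properties. ∎

### Maps between blocks

Fix a colouring showing that $\Gamma$ and $\Gamma'$ are bisimilar. If there are no branching classes, both graphs are thick blocks and the groups are isomorphic. So assume there are branching classes.

Let $J$ and $J'$ be the sets of flags at branching classes of $\Gamma$ and $\Gamma'$. For each such flag $i=(B,\alpha)$, choose $s_i\in B\cap\alpha$. The lines $g\langle s_i\rangle\subset A_B$ are the *ports of kind $i$*, and they have the colour of $\alpha$. All vertices of $B\cap\alpha$ are conjugate in $A_B$, because a simple path between vertices of a block stays in the block.

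**Lemma 7.3.** *Let $i=(B,\alpha)\in J$ and $i'=(B',\alpha')\in J'$ be alike. There are a quasi-isometry $f_{ii'}:A_B\to A_{B'}$, a colour-preserving bijection of ports and a constant $K$ with the following property. The partner of any port $g\langle s\rangle$ can be written $g'\langle s'\rangle$, with*
$$d\big(f_{ii'}(gs^n),g's'^n\big)\le K\qquad(n\in\mathbb Z).\tag{5}$$
*Moreover $\langle s_i\rangle$ is matched with $\langle s_{i'}\rangle$, with $g=g'=1$.*

*Proof.* It suffices to match some port of kind $i$ with one of kind $i'$, since we can then compose with left translations.

For thick blocks, use the twist isomorphism $\varphi$. Each chosen generator $s$ satisfies $\varphi(s)=ws'w^{-1}$ for a chosen generator $s'$ of the same colour. Match $g\langle s\rangle$ with $\varphi(g)w\langle s'\rangle$.

For bridges, take $F$ from Lemma 7.1, matching the axes of $s_i$ and $s_{i'}$. The bijection of boundary lines preserves colours. This is clear if the ends of $B$ have one colour. Otherwise both labels are even, and the chequerboard statement applies.

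Use the map $F\times\mathrm{id}$ in the coordinates of Lemma 7.2. Over a boundary line $\ell$ of branching colour, the ports form one free orbit of the centre $\langle z\rangle$. Choose ports $g\langle s\rangle$ over $\ell$ and $g'\langle s'\rangle$ over $\ell'$, with $g,g'$ over the origins and $|\eta(g)-\eta'(g')|\le1$. Match $gz^k\langle s\rangle$ with $g'z'^k\langle s'\rangle$ for all $k$. The two lemmas give (5). ∎

### Trees of pieces

A *piece* is a copy of the Cayley graph of a block group. To *attach* a piece, through its port $x\langle s_j\rangle$, to a port $y\langle s_i\rangle$ of another piece, add an edge from $xs_j^n$ to $ys_i^n$ for every $n$. We call these edges *rungs*. The attached piece is a *child of kind $j$*, and $x\langle s_j\rangle$ is its *base port*.

A *pattern* is a matrix $N=(N_{ij})_{i,j\in J}$ of nonnegative integers, with $N_{ij}=0$ unless $i,j$ are flags at the same class. Fix a root piece. Build a graph $X(N)$ by recursively attaching $N_{ij}$ children of kind $j$ to every port of kind $i$, including base ports. Left translations of the pieces show that $X(N)$ is well defined up to isomorphism.

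Let $N^0_{ij}$ be $1$ if $i,j$ are distinct flags at the same class, and $0$ otherwise.

**Lemma 7.4.** *$A_\Gamma$ is quasi-isometric to $X(N)$ for every pattern $N\ge N^0$.*

*Proof.* We use two moves. Each keeps the pieces and changes only the rungs. The ends of every new rung are uniformly close in the old graph, and conversely. So each move is bi-Lipschitz.

*Filling.* Suppose a tree of pieces follows a pattern $N$, except that base ports may have too few children. Suppose a base port $x\langle s_i\rangle$ lacks $d\le N_{ij}$ children of kind $j$. Let $z$ generate the centre of an edge group of this piece containing $s_i$. For every $k\ge0$, move $d$ children of kind $j$ from $xz^{k+1}\langle s_i\rangle$ to $xz^k\langle s_i\rangle$. The end of each rung moves from $xz^ks_i^nz$ to $xz^ks_i^n$, a bounded distance. Doing this simultaneously in all pieces and for all $j$ gives $X(N)$.

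*Sliding.* Suppose $N_{ij}\ge1$ and $N_{jl}\ge1$. At every port $p$ of kind $i$ in $X(N)$ that is not a base port, choose a child $Q$ of kind $j$. Choose a child of kind $l$ at the base port of $Q$, and reattach it to $p$ by following the rungs of $Q$. The pieces $Q$ are not themselves reattached, since they are not attached to base ports. So these slides can be done simultaneously. After filling, we have increased $N_{il}$ by one.

Every branching class has at least two flags. Starting from $N^0$, sliding lets us increase any diagonal entry, and then any permitted entry. So any two patterns $N\ge N^0$ can be enlarged to a common pattern, and all the graphs $X(N)$ are quasi-isometric.

It remains to compare $A_\Gamma$ with $X(N^0)$. The group $A_\Gamma$ is the fundamental group of the tree of groups formed by its blocks and cut vertices. Conjugating an edge inclusion inside a vertex group does not change the fundamental group. So $A_\Gamma$ is isomorphic to the group obtained from the block groups by identifying, for each branching class $\alpha$, all the elements $s_{(B,\alpha)}$. This is again a tree of groups, whose vertices are the blocks and the branching classes.

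Its Cayley graph is a tree of pieces glued along ports. Each gluing line identifies one port of each kind at some class. Choose a root, and replace the identifications by rungs running to the port nearest the root. Collapsing the rungs is a quasi-isometry. The new graph follows $N^0$, except that base ports have no children. Filling gives $X(N^0)$. ∎

**Proof of Theorem A, (3)$\Rightarrow$(1).** Being alike is an equivalence relation on $J\sqcup J'$. Let $i\in J$, and let $\tau$ be an equivalence class with the colour of $i$. By bisimilarity, $\tau$ contains a flag at the same odd class as $i$. So for a fixed large $n_0$ we can choose a pattern $N\ge N^0$ such that
$$\sum_{j\in\tau\cap J}N_{ij}=n_0$$
for all such $i$ and $\tau$. Choose $N'$ for $\Gamma'$ in the same way, with the same $n_0$. Take the root pieces from a pair of alike flags. By Lemma 7.4, it suffices to construct a quasi-isometry $X(N)\to X(N')$.

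Map root to root by Lemma 7.3. Suppose a piece has been mapped, and its ports $y\langle s\rangle$ and $y'\langle s'\rangle$ are matched as in (5). They have the same colour, so each has $n_0$ children from every class $\tau$ of that colour. Match these children bijectively, respecting $\tau$.

Consider matched children of kinds $j$ and $j'$. Choose $x$ and $x'$ so that their rungs join $xs_j^n$ to $ys^n$, and $x's_{j'}^n$ to $y's'^n$. Map the first child to the second by $xg\mapsto x'f_{jj'}(g)$. Continue recursively.

This gives a bijection of pieces and, on each piece, a translate of one of finitely many quasi-isometries. Let $K$ be a common constant for them in (5). The ends of every rung are sent to points at distance at most $2K+1$. So the resulting map is coarsely Lipschitz. The quasi-inverses on the pieces satisfy the same kind of estimates, and they assemble to a coarsely Lipschitz quasi-inverse. ∎
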